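# A Kosterlitz–Thouless Phase in an Attractive Hubbard Model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a two-dimensional Hubbard model whose only interaction is a uniform on-site attraction can have a Kosterlitz–Thouless phase. For every $U<0$ we construct a real, periodic, finite-range hopping matrix with the following property. On an interval of positive temperatures, pair correlations decay as a power law and the superfluid density stays positive in the thermodynamic limit. The free-energy cost of a quarter flux quantum is bounded below uniformly in the lattice size. The lattice has a large unit cell, and the nearest-neighbour square lattice is not covered.

PACS numbers: 71.10.Fd, 74.20.-z

The evidence for a Kosterlitz–Thouless (KT) transition [1] in the attractive Hubbard model is numerical. Assaad, Hanke and Scalapino [2] threaded a quarter flux quantum through lattices of up to $8\times8$ sites and found, at three-quarter filling, an energy response that grows with size. Later simulations refined the transition temperature [3]. The analytical results known to us limit superconductivity from above: pair correlations decay at least as a power [4], and the kinetic energy bounds the superfluid density [5]. Fröhlich and Spencer proved that a KT phase exists for classical spins [6,7]. We know of no such proof for fermions with on-site interactions, on any lattice.

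In this letter we give one, at finite values of all parameters. The lattice consists of clusters with Lieb's large ground-state pseudospin [8], joined by Aharonov–Bohm cages, which are known to transmit only pairs [9]. The main step is an exact decomposition of the fermionic partition function into nonnegative integer-current models with rare defects.

We consider the Hamiltonian
$$H(\Phi)=\sum_{z,z',\sigma}t_{zz'}(\Phi)\,c^\dagger_{z\sigma}c_{z'\sigma}+U\sum_z\left(n_{z\uparrow}-\tfrac12\right)\left(n_{z\downarrow}-\tfrac12\right)\tag{1}$$
on a torus of $L\times L$ unit cells. The diagonal of $t_{zz'}$ includes the chemical potential. Hopping to the next cell in the horizontal direction carries the phase $2\pi\Phi/(L\Phi_0)$. As in [2], let $Z(\Phi)=e^{-\beta F(\Phi)}=\mathrm{Tr}\,e^{-\beta H(\Phi)}$, and define $D_s$ by
$$F(\Phi)=F(0)+(\Phi/\Phi_0)^2D_s+O(\Phi^4).$$
Let $P(x,y)=\langle c^\dagger_{z\uparrow}c^\dagger_{z\downarrow}c_{z'\downarrow}c_{z'\uparrow}\rangle$ at $\Phi=0$, where $z,z'$ are the copies of one marked site in the cells $x\ne y$.

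**Theorem.** *Let $U<0$ and $R\ge1$. There are a real symmetric periodic hopping matrix, connecting only equal or adjacent cells, and constants $\beta_0,c>0$ such that, for all $\beta\in[\beta_0,2\beta_0]$ and all sufficiently large even $L$,*
$$P(x,y)\ge c\,(1+|x-y|)^{-1/R},\qquad \beta D_s\ge R,\qquad \beta\,[F(\Phi_0/4)-F(0)]\ge R.\tag{2}$$

Together with [4], the first bound gives algebraic order. At high temperature the usual cluster expansion gives exponentially decaying $P$ and an exponentially small flux response, so the model has a phase transition. The signal measured in [2] is $E(\Phi_0/4)-E(0)=\partial_\beta\{\beta[F(\Phi_0/4)-F(0)]\}$. By (2), its integral over $[0,\beta_0]$ remains at least $R$ as $L\to\infty$.

We first describe the lattice. Put $u=-U$. Each cell contains one *grain* and two *links*, which join neighbouring grains along the bonds of a square lattice.

A grain has four hub sites and $N$ leaf sites $\ell_1,\dots,\ell_N$, with $N$ even. The marked site is a hub. The grain also has four *ports*, which are orbitals supplied by the adjacent links. Each hub is connected by hopping $-t$ to every leaf and to its own port. We add a small term $vQ$, with $Q=n_{12}-n_{34}$, where $n_{rs}$ counts the electrons in the orbital $(\ell_r-\ell_s)/\sqrt2$. These terms and the interaction on hubs and leaves form the grain Hamiltonian $H_g$.

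A link has sites $a_1,\dots,a_m$, $b_1,\dots,b_m$ and $2m-2$ auxiliary sites. Let $a$ and $b$ be the normalized uniform orbitals on the first two groups. The link supplies the port $p=(a+b)/\sqrt2$ to the grain in its own cell, and $q=(a-b)/\sqrt2$ to the neighbouring grain.

Complete $a$ and $b$ to real orthonormal bases on their groups, and join each new orbital by unit hopping to its own auxiliary site. These dimers, with the interaction on the auxiliary sites and an energy $\Delta$ per electron, form the *reservoir* of the link. We set its vacuum energy to zero.

To rewrite the interaction on the $a_r$, choose $m-1$ real vectors $\chi_g$ of squared norm $m$, orthogonal to each other and to the constants. Put $O_g=\sum_r\chi_g(r)n_{a_r}$, and do the same for the $b_r$. After adding a uniform potential on these $2m$ sites, their interaction is, up to a constant,
$$-\frac\gamma2\,(X_\uparrow X_\downarrow+Y_\uparrow Y_\downarrow)-\gamma\sum_gO_{g\uparrow}O_{g\downarrow},\qquad\gamma=u/m,\tag{3}$$
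$$X=(n_p-\tfrac12)+(n_q-\tfrac12)+N_a+N_b,\qquad Y=c_p^\dagger c_q+c_q^\dagger c_p+N_a-N_b .$$
Here $N_a,N_b$ count the electrons in the new orbitals. Since $\sum_r\chi_g(r)=0$, every term of $O_g$ contains a reservoir operator.

Thus (1) is the sum of the grain Hamiltonians, the reservoir Hamiltonians and the terms (3). A phase change of $q$ moves the flux into (3). A pair crossing a horizontal link then acquires the phase $A=4\pi\Phi/(L\Phi_0)$.

The proof uses auxiliary numbers $k,k',K_0,\delta,\Lambda$. We choose
$$k,\quad k',\quad K_0,\quad 1/\delta,\quad\Lambda,\quad N,\quad t,\quad m,\quad\Delta$$
in this order, each sufficiently large given its predecessors. None depends on $L$.

We need two facts about integer currents $J$ on the torus. For summable link weights $w_e\ge0$, put
$$Z^w_\rho(A)=\sum_{\mathrm{div}J=\rho}e^{iA\cdot J}\prod_ew_e(J_e),\qquad Z^w_\rho=Z^w_\rho(0).$$
Let $s$ be a unit source at $x$ and a unit sink at $y$. Write $C^w=Z^w_s/Z^w_0$ and $r^w(A)=Z^w_0(A)/Z^w_0$. The Villain weight is $g_k(j)=e^{-j^2/2k}$, and $1_0$ denotes the indicator of $j=0$.

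Say that $w$ *dominates* an even weight $w'$ if the kernel $w(\frac{a+b}2)\,w'(\frac{a-b}2)$ is positive semidefinite on each parity class of integers $a,b$. The following lemma uses Ginibre's duplication method [10].

**Lemma 1.** *(i) If $w_e$ dominates $w'_e$ on every link, then for every $\rho$,*
$$Z^w_{\rho+s}+Z^w_{\rho-s}\ge2Z^w_\rho\,C^{w'},\qquad|Z^w_\rho(A)|\le Z^w_\rho\,r^{w'}(A).$$
*(ii) There are $\eta_k,\delta_k>0$ such that, if $w>0$ is even and the second differences of $\log w$ are at most $\eta_k$ in modulus, then both $w$ and $w+\delta_kw(0)1_0$ dominate $g_k$.*

*Proof.* (i) For currents $J,J'$ with weights $w,w'$, put $a=J+J'$ and $b=J-J'$. The product weight is a positive semidefinite kernel in $(a,b)$. Evaluating its quadratic form on $1[\mathrm{div}\,a=\rho+s]-1[\mathrm{div}\,a=\rho-s]$ gives the first inequality. For the second, evaluate it on $1[\mathrm{div}\,a=\rho]\sin\frac{A\cdot a+\vartheta}2$, with $\vartheta$ arbitrary, and use
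$$\cos(A\cdot J')-\cos(A\cdot J+\vartheta)=2\sin\tfrac{A\cdot a+\vartheta}2\,\sin\tfrac{A\cdot b+\vartheta}2 .$$

(ii) Divide the kernel by $\sqrt{w(a)w(b)}$. With $l=(a-b)/2$, it equals $g_k(l)$ times a factor between $e^{-\eta_kl^2/2}$ and $e^{\eta_kl^2/2}$. The Toeplitz kernel $g_k(l)$ is bounded below by $c_k=\min_\theta\sum_lg_k(l)e^{il\theta}>0$. The correction has norm at most $\sum_lg_k(l)(e^{\eta_kl^2/2}-1)$, which is below $c_k/2$ for small $\eta_k<1/k$. The added term has entries $\delta_kw(0)g_k(a)/w(a)\le\delta_k$, located at $b=-a$. Take $\delta_k=c_k/2$. ∎

The next lemma is a torus form of the Fröhlich–Spencer result.

**Lemma 2.** *For large $k$ and even $L$, $C^{g_k}\ge c(k)(1+|x-y|)^{-C/k}$ with an absolute constant $C$. As $k\to\infty$, the total variation distance between the law of the horizontal winding number and the law proportional to $g_k$ tends to zero, uniformly in $L$.*

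*Proof.* We use Theorem 1.6 of [7]. Let $\psi$ be the Gaussian free field on the faces, at inverse temperature $1/(4\pi^2k)$ and with $\psi\in[-\pi,\pi)$ at one face. Let $\lambda$ be a Fejér kernel. For large $k$, the theorem writes $I(\xi)=\mathbb E\prod_x\lambda(\psi_x+\xi_x)$, for every real $\xi$, as a convex combination of terms
$$\mathbb E\prod_\varrho\left[1+z_\varrho\cos(\langle\psi,\bar\varrho\rangle+\langle\xi,\varrho\rangle)\right].$$
In each term the $\varrho$ are neutral integer densities with disjoint supports and diameters $d_\varrho$, and
$$|z_\varrho|\le\exp\left[-ck\left(\|\varrho\|_2^2+\log(1+d_\varrho)\right)\right].$$
The coefficients, the densities and the real data $z_\varrho,\bar\varrho$ do not depend on $\xi$.

Let $Z[J]$ be the Villain weight of all currents that differ from $J$ by plaquette loops. Write $J=J^\perp-\mathrm{curl}\,\xi/2\pi$, with $J^\perp$ orthogonal to these loops. As the degree of $\lambda$ tends to infinity,
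$$Z[J]/Z[0]=e^{-\|J^\perp\|^2/2k}\lim I(\xi)/I(0).$$
The limit is at most one, by Poisson summation.

For a lower bound, use $I(\xi)=I(-\xi)$ and the arithmetic–geometric mean inequality. This loses at most $\exp(-C\sum_\varrho|z_\varrho|\vartheta_\varrho^2)$, where $\vartheta_\varrho$ is $\langle\xi,\varrho\rangle$ reduced modulo $2\pi$. The increments of $\xi$ equal $\pm2\pi J^\perp_e$ modulo $2\pi$. Neutrality therefore gives
$$\vartheta_\varrho^2\le C\|\varrho\|_2^4\,d_\varrho\sum_e(J_e^\perp)^2,$$
where the sum is over links within distance $d_\varrho$ of a fixed point of the support. A link occurs in these sums for at most $Cd^2$ densities of diameter $d$. Hence
$$e^{-(1/2k+Ce^{-ck})\|J^\perp\|^2}\le Z[J]/Z[0]\le e^{-\|J^\perp\|^2/2k}.$$

For a closed current, $\|J^\perp\|^2$ is the squared length of its winding vector. For a shortest path from $x$ to $y$, it is the effective resistance plus $O(1)$, hence $O(\log(2+|x-y|))$. Both claims follow. ∎

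We now turn to the grains. Following Lieb [8], write a state as a matrix $W$ on the spinless Fock space. A real operator $B_\uparrow B_\downarrow$ then acts by $W\mapsto BWB^T$, which is completely positive (CP).

**Lemma 3.** *Let $H$ be a grain or dimer Hamiltonian. In each sector $N_\uparrow=N_\downarrow=n$ it has a unique ground state $W_n$, which is positive definite. Let $E_n$ be its energy, normalize $\mathrm{Tr}\,W_n^2=1$, and put*
$$T_\tau=e^{-\tau H},\qquad \Pi_\tau(W)=\sum_ne^{-\tau E_n}W_n\mathrm{Tr}(W_nW).$$
*Then $T_\tau-\varphi(\tau)\Pi_\tau$ is CP for a nondecreasing $\varphi\le1$ with*
$$\varphi(\tau)\ge c\min(1,\tau)^\nu,\qquad1-\varphi(\tau)\le Ce^{-c\tau}.$$
*If $\min_nE_n=0$, then also $\|T_\tau-\Pi_\tau\|\le Ce^{-c\tau}$. The constants may depend on the cluster, but are uniform for small $v$.*

*Proof.* Let $h$ be the one-body part for one spin. Expanding in $u$ writes $T_\tau$ in Kraus form. By analyticity in the insertion times, its Kraus operators span $e^{-\tau h}\mathcal A$. Here $\mathcal A$ is the unital algebra generated by all $e^{sh}n_ze^{-sh}$, with $s$ real and $z$ an interacting site.

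The commutators $[n_z,[n_{z'},h]]$ isolate the bonds between interacting sites. Each such site has at most one noninteracting neighbour, so $[n_z,h]$ then isolates the remaining bonds. Further commutators and connectivity give all $c_z^\dagger c_{z'}$. Thus $\mathcal A$ consists of all number-conserving operators, and the Choi matrix of $T_\tau$ is positive definite on $\mathcal A$ for $\tau>0$. The Perron–Frobenius theorem gives the claim about $W_n$.

The Choi determinant is analytic in $(\tau,v)$ and can vanish only at $\tau=0$. By Łojasiewicz's inequality, the smallest eigenvalue is at least $c\tau^\nu$ for $\tau\le1$. The Kraus operators of $\Pi_\tau$ lie in $\mathcal A$, so the first bound on $\varphi$ follows. Since $T_\tau\Pi_s=\Pi_\tau T_s=\Pi_\tau\Pi_s=\Pi_{\tau+s}$,
$$(T_\tau-\varphi\Pi_\tau)(T_s-\varphi'\Pi_s)=T_{\tau+s}-[1-(1-\varphi)(1-\varphi')]\,\Pi_{\tau+s}.$$
This gives monotonicity and the exponential bound. Finally, if all $E_n\ge0$, the CP remainder maps the positive definite matrix $\oplus_nW_n$ below $(1-\varphi)\oplus_nW_n$. Its norm is therefore $O(1-\varphi)$. ∎

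At $v=0$ a grain is bipartite and has pseudospin SU(2) symmetry [11]. If the ports also carried the interaction $U$, Lieb's theorem [8] would give its half-filled ground state the pseudospin $S=N/2$, half the sublattice imbalance. The uniqueness in Lemma 3 holds throughout as this extra interaction is switched off, so the pseudospin remains $S$. Label the sectors by $M=n-(N+8)/2$. Their ground states form one multiplet for $|M|\le S$, and have higher energy otherwise.

By the Wigner–Eckart theorem, a port has the following matrix elements in this multiplet:
$$\zeta_M=|\langle M+1|c_{p\uparrow}^\dagger c_{p\downarrow}^\dagger|M\rangle|=\frac\zeta S\sqrt{(S-M)(S+M+1)},$$
$$\langle n_{p\sigma}-\tfrac12\rangle=\zeta M/S,\qquad\langle(n_{p\uparrow}-\tfrac12)(n_{p\downarrow}-\tfrac12)\rangle=d.\tag{4}$$
As $t\to\infty$, the state $M=S$ tends to the closed shell that fills the four negative modes and the $N$ zero modes. The zero modes have total weight $\omega=1/(4+1/N)$ on each port, so $\zeta\to\omega/2$ and $d\to\omega^2/4$. For large $t$, both $\zeta$ and $\sqrt d$ therefore lie in $[1/11,1/7]$, whatever $N$ is.

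Next we switch on $v$. A permutation of leaves reverses $Q$, so the energies are even in $v$. Since $Q$ is a component of a pseudospin vector, the second-order shift has the form $v^2(\mathrm{const}+\chi M^2)$.

We claim that $\chi>0$ for large $t$. At $M=S$ the shift is $O(v^2/t)$, because the closed shell has a gap of order $t$. At $M=0$, Jensen's inequality shows that the energy is lowered by at least
$$v^2\langle Q^2\rangle^2\big/\tfrac12\langle[Q,[H_g,Q]]\rangle .$$
The denominator is $O(u)$, because $Q$ commutes with the hopping. As $t\to\infty$, this state tends to the uniform superposition of $N/2$ pairs in the $N$ zero modes, in which $\langle Q^2\rangle\ge2$. This proves the claim.

Set $\beta_0=K_0m/(u\zeta^2)$ and $v^2=1/(\chi\beta_0S)$, and shift the ground energy of the grain to zero. For $\beta\in[\beta_0,2\beta_0]$ and $|M|\le S$, as $m\to\infty$,
$$K:=\beta\gamma\zeta^2\in[K_0,2K_0],\qquad\beta E_M=\frac\beta{\beta_0}\,\frac{M^2}S+o(1).\tag{5}$$
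In particular, $\beta\gamma$ is bounded independently of $N$ and $m$. All estimates below are uniform over this range of $\beta$.

We now expand $Z=Z(0)$ in the link interactions (3). A term is a set of *events*, each with a link, a time and a type $X$, $Y$ or $O_g$. Split each operator into monomials, counting $n_p-\frac12$ and $n_q-\frac12$ as one monomial each. Let $\alpha,\alpha'$ record the choices for the two spins. Up to normalization,
$$Z=\int\sum_{\alpha,\alpha'}\mathsf s(\alpha)\mathsf s(\alpha')\prod_iG_i(\alpha,\alpha')\prod_eG_e(\alpha,\alpha').\tag{6}$$
The integral is over events, with the rates in (3). The real factor $\mathsf s$ contains coefficients and fermion signs. The matrix $G_i$ is the trace over grain $i$ with the chosen insertions, divided by $\mathrm{Tr}\,e^{-\beta H_g}$. The matrix $G_e$ is the corresponding trace over a reservoir. Hölder's inequality gives $|G_i|\le1$ entrywise.

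The propagators are CP, so each $G$ is a Gram matrix and is positive semidefinite. By the Schur product theorem, **splitting these matrices into positive semidefinite parts splits (6) into nonnegative terms**. We make three splittings. Take $\Lambda$ divisible by four, and put
$$\kappa(n)=1-1/\Lambda\quad(n\le\Lambda),\qquad\kappa(n)=e^{-n^{3/2}}\quad(n>\Lambda).$$

The first splitting removes the reservoirs. Let $\mathsf e(\alpha)$ indicate that no chosen monomial acts on a given reservoir. Suppose its link has $n$ events, all of type $X$ or $Y$. Apply Lemma 3 to each dimer in the longest interval between events, and keep only the empty state. The energy $\Delta$ multiplies the propagator by a CP map that fixes this state, so $\varphi$ can be taken independent of $\Delta$. Since $X$ and $Y$ conserve the reservoir's particle number,
$$G_e\succeq\varphi\big(\beta/(n+1)\big)^{2m}\,\mathsf e\mathsf e^T\succeq\kappa(n)\,\mathsf e\mathsf e^T.$$
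For the last step, note that $m=O(\beta)$. The prefactor is thus $1-o(1)$ for $n\le\beta^{3/4}$, and at least $\exp(-Cn^{4/3}\log n)$ otherwise.

Call the part $\kappa(n)\mathsf e\mathsf e^T$ *plain*. Call the remainder, together with all terms containing an $O_g$, *irregular*. As $\Delta\to\infty$, $G_e\to\mathsf e\mathsf e^T$ for almost all event times, since every other contribution has an electron in the reservoir for a positive time. By dominated convergence, the total absolute weight of the irregular part tends to that of the factor $1-\kappa(n)$. This is arbitrarily small for large $\Lambda$.

The second splitting applies to grains whose four links are plain. On a plain link, $\alpha$ specifies the direction of each $Y$ event and the end at which each $X$ event acts. Let $j$ be the net number of forward $Y$ events. We use the following terms.

- A link is *short* if $n\le\Lambda$. It is *long* if $n=|j|>\Lambda$ and its $r$-th event lies in the $r$-th of $n$ equal subintervals of $[0,\beta]$.
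- Two events on equal or adjacent links are *separated* if their times differ by at least $\beta\bar n^{-4}$. Here $\bar n$ is the largest of $\Lambda$ and the event numbers of those links. Separation of an event from $0$ and $\beta$ is defined in the same way.
- A grain is *admissible* if its links are short or long, and their events are separated from each other and from $0,\beta$.

Let $n_Y$ count the $Y$ events at grain $i$, and let $n_X$ count the $X$ events acting on it. On the indices of its four links, define
$$G_i^0=\delta_{\alpha\alpha'}\,1[\text{admissible}]\;1[\mathrm{div}\,j(i)=0]\;\zeta^{n_Y}d^{n_X}\prod_{e\ni i}\kappa(n_e).$$
We claim that
$$G_i\succeq G_i^0.\tag{7}$$

Replace $T$ by $\Pi$ between events, and call the result $G_i^\Pi$. This matrix is block diagonal in the directions of the $Y$ events. Each block is a sum over the initial value of $M$, with weight $e^{-\int E_{M(\tau)}d\tau}/\mathrm{Tr}\,e^{-\beta H_g}$. By (4), as $m\to\infty$, a $Y$ event contributes $\zeta_M$ and an $X$ event contributes the tensor factor
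$$\begin{pmatrix}1&\zeta M/S\\ \zeta M/S&d\end{pmatrix}.$$

Suppose first that all four links are short and the events are separated. Lemma 3 gives $G_i-G_i^\Pi\to0$ uniformly as $m\to\infty$. By (5), $M$ is of order $\sqrt S$, and its bounded changes have vanishing energy cost as $N\to\infty$. Thus $G_i$ approaches the diagonal matrix $\zeta^{n_Y}d^{n_X}$ on indices of zero divergence, and it vanishes identically on the others. The diagonal entries are bounded below in terms of $\Lambda$. This proves (7) in this case, and shows that $G_i-G_i^0$ has entries $O(1/\Lambda)$ there.

Otherwise, let $n>\Lambda$ be the largest event number. Long links transfer charge at an almost constant rate, so an admissible history has $|M(\tau)-M(0)|\le7\Lambda$. Keep only the terms with $|M(0)|\le\sqrt S$. Their total weight is bounded below by an absolute constant, and each event loses at most a factor two. Lemma 3 then bounds $G_i$ below by the diagonal matrix $\zeta^{n_Y}d^{n_X}$, restricted to admissible indices of zero divergence, times
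$$c\,2^{-4n}\varphi(\beta n^{-4})^{4n+1}.$$
The power of $\varphi$ exceeds $1/2$ for $n\le\beta^{1/5}$, and exceeds $e^{-C_{N,t}\,n\log n}$ otherwise. For large $\Lambda$ and $m$, the whole factor exceeds $\kappa(n)$. This proves (7).

The same lower bound allows a pair to be created or removed at the marked site at time zero. Its matrix elements are positive because the $W_n$ are positive definite. The modified matrices are therefore at least $c_1G_i^0$, with the divergence constraint shifted by $\pm1$, for some $c_1>0$ independent of $L$. We call a grain *classical* when $G_i^0$ is chosen.

The third splitting makes the currents independent of the event times. Colour the links with four ordered colours so that adjacent links differ. Let $\mu$ be the weight on one link with rate $\gamma\zeta^2/2$ for each direction of $Y$ and rate $\gamma d/2$ for each end of $X$, multiplied by $e^{-\beta\gamma d}$. It gives the current $j$ the Bessel weight $I_j(K)$.

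Let $\mathcal E_e$ require that $e$ be short or long, with its events separated from each other, from $0,\beta$, and from those on adjacent links of earlier colour. Whatever the events on those links are,
$$f_e(j):=\int_{\mathcal E_e,\ \text{current }j}\kappa(n)^3\,d\mu\ \ge\ f(j):=(1-\epsilon_\Lambda)\,I_j(K)\,e^{-(|j|-\Lambda/4)_+^2/K},\tag{8}$$
for a suitable $\epsilon_\Lambda\to0$.

To see this, note that each event must avoid times of total length at most $16\beta\max(n,\Lambda)^{-3}$. Separation therefore fails with probability at most $16/\Lambda$, for short and for long links. There are three ranges of $j$.

- For $|j|\le\Lambda/2$, the conditional probability of $n>\Lambda$ tends to zero uniformly.
- For $\Lambda/2<|j|\le\Lambda$, keep only $n=|j|$, which has conditional probability at least $e^{-K-\beta\gamma d}$. The Gaussian factor in $f$ absorbs this loss.
- For $|j|>\Lambda$, the subintervals cost a further $n!/n^n\ge e^{-n}$, and $\kappa^3=e^{-3n^{3/2}}$. The Gaussian factor absorbs these as well.

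On each link between classical grains, write $1=y_e+(1-y_e)$, where
$$y_e=1_{\mathcal E_e}\,f(j)/f_e(j)\in[0,1].$$
As $\Lambda\to\infty$, $y_e\to1$ almost everywhere.

We also record that the second differences of $\log f$ are at most $4/K$ in modulus. Indeed, log-concavity of $I_j$ and the identity $I_{j-1}-I_{j+1}=(2j/K)I_j$ place $\log(I_j/I_{j+1})$ between $\mathrm{arsinh}(j/K)$ and $\mathrm{arsinh}((j+1)/K)$ for $j\ge0$. By Lemma 1, $f$ dominates $g_{k'}$ for large $K_0$.

Call the irregular links, the remainders $G_i-G_i^0$ and the factors $1-y_e$ *defects*. Let $Z(B)\ge0$ be the contribution with defect set $B$. *Freeze* every link that does not carry $y_e$, and every link adjacent to such a link. Then repeatedly freeze any link adjacent to a frozen link of later colour. With four colours, the frozen set $\Gamma(B)$ lies within a fixed distance of $B$. The other links are *free*.

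At a grain touching a free link, admissibility follows from the four conditions $\mathcal E_e$. No other frozen factor depends on the times of free events.

Neither do the fermion signs. The indices $\alpha,\alpha'$ agree on every link touching a classical grain. Group the remaining grains and their reservoirs into connected sets. Events internal to a set are even operators, so the sign needed to separate the sets is the same for $\alpha$ and $\alpha'$, and cancels.

We can therefore integrate the free events, from the last colour to the first. By (8), each free link gives exactly $f(j)$, apart from a common normalization. Hence
$$Z(B)=\int d\mathsf m_B\;Z^{f}_{\rho}\big|_{\text{free links}}.\tag{9}$$
Here $\mathsf m_B$ is a nonnegative measure on the frozen data, and $\rho$ is the source distribution they impose.

We next show that defects are rare under the probability $Z(B)/Z$. Represent the divergence constraint at each classical grain by an angle $\theta_i$. A free link becomes
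$$V_e=\sum_jf(j)e^{ij(\nabla\theta_e+A_e)}\ge\tfrac12e^{-K},$$
where the bound holds for large $\Lambda$ because $f\to I_\cdot(K)$ in $\ell^1$. Connected components of the frozen set factorize. Thus
$$Z(\Phi)\propto\int d\theta\,\prod_eV_e\;\Xi(\theta,\Phi),\tag{10}$$
where $\Xi$ is the partition function of a hard-core gas of components. Their activities are real, because time reversal preserves all three splittings and reverses the currents.

A component with $b$ defects has activity at most $\epsilon^b$ in modulus, where $\epsilon$ can be made arbitrarily small. To check this, note that it has $O(b)$ links. Each plain link has bounded total absolute weight, since $\beta\gamma$ is bounded, and all grain factors are bounded by two. Each irregular link has small total weight. The factors $G_i-G_i^0$ and $1-y_e$ are small in $L^1$, since non-short or non-separated configurations have small weight for large $\Lambda$. A fixed fraction of these factors depend on disjoint sets of links, so their small integrals multiply. The constants in this estimate depend only on $K_0$. It remains valid with an extra factor two per event.

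The cluster expansion [12] therefore converges uniformly in $\theta$. For a set $B'$ of possible defects, put
$$\mathcal Y(B')=\sum_{B\subset B'}\delta^{-|B|}Z(B).$$
This has the form (10), with activities at most $(\epsilon/\delta)^b$. For $\epsilon\ll\delta$ its integrand is positive, and adding one element to $B'$ changes the integrand by a factor at most two.

Now enlarge $B$ by independently adding each possible defect with probability $\delta$. The enlarged set has law proportional to $[\delta/(1-\delta)]^{|B'|}\mathcal Y(B')$. Each of its one-site conditional probabilities is at most $3\delta$. So $B$ is stochastically dominated by an independent set of density $3\delta$. By the theorem on finitely dependent fields [13], $\Gamma(B)$ is dominated by an independent set of links whose density tends to zero with $\delta$.

It remains to compare with the undiluted Villain model, in the spirit of [14]. Let $C_\Gamma$ and $r_\Gamma$ refer to the weight $g_{k'}$ with the links $\Gamma$ removed. The weight $g_{k'}$ dominates both itself and $1_0$. By Lemma 1, $C_\Gamma$ decreases and $r_\Gamma$ increases with $\Gamma$.

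The model with weight $w=g_{k'}+\delta_k1_0$ is a mixture of these diluted models. In that mixture, a link is removed with conditional probability at least $\delta_k/(\delta_k+\sum_jg_{k'}(j))$. For small $\delta$, its removed set therefore dominates $\Gamma(B)$. Since $w$ dominates $g_k$ for large $k'$, we obtain
$$\mathbb E\,C_{\Gamma(B)}\ge C^w\ge C^{g_k},\qquad\mathbb E\,r_{\Gamma(B)}\le r^w\le r^{g_k}.\tag{11}$$

For the pair correlation, make the same splittings in the numerator of $P(x,y)$, and keep only terms in which $x$ and $y$ are classical. This gives (9) with sources $\rho\pm s$ and a factor $c_1^2$. For the omitted sets $B$ we have $C_{\Gamma(B)}=0$. Using $P(x,y)=P(y,x)$, Lemma 1 and (11), we find
$$P(x,y)\ge c_1^2\,C^{g_k}.$$
Lemma 2 gives the first bound in (2).

For the flux response, let $Z'(\Phi)$ omit the terms with a frozen component of at least $L$ links. The cluster expansion in (10) gives $Z(\Phi)/Z'(\Phi)=1+O(e^{-cL})$. The expansion also converges for $|\mathrm{Im}\,\Phi|\le\Phi_0/L^2$, where the integrand changes by a bounded factor. Cauchy's estimate thus makes the first two derivatives of $\log(Z/Z')$ exponentially small as well.

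The remaining components do not wind around the torus, so the flux can be gauged away inside each of them. Their phase is then that of any integer current on the component with the same boundary sources. Consequently $Z'(\Phi)/Z'(0)$ is the characteristic function of a symmetric integer winding number $\mathcal W$, evaluated at $\vartheta=4\pi\Phi/\Phi_0$. Lemma 1, (9) and (11) give
$$\langle\cos\vartheta\mathcal W\rangle\le r^{g_k}(A)+O(e^{-cL}).$$

At $\Phi=\Phi_0/4$ we have $\vartheta=\pi$, and Lemma 2 makes the right side arbitrarily small for large $k$ and $L$. This proves the third bound in (2). At $\vartheta=k^{-1/2}$ the right side tends to $e^{-1/2}$. Since $1-\cos x\le x^2/2$, it follows that $\langle\mathcal W^2\rangle\ge k/2$. Finally $\beta D_s=8\pi^2\langle\mathcal W^2\rangle+o(1)$, which proves the second bound and the theorem. ∎

In conclusion, a uniform on-site attraction and real finite-range hopping suffice for KT superconductivity in two dimensions. The flux response introduced in [2] survives the thermodynamic limit in the model constructed here. The proof needs the cages, which prevent coherent single-electron motion between grains, and it needs a large unit cell. It does not settle the nearest-neighbour model at $U/t=-4$ and three-quarter filling. Nor does it determine the transition temperature or show that the energy response sharpens to a delta function.
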